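\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E^1}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bL}{\mathbf L}
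\newcommand{\bD}{\mathbf D}
\newcommand{\fs}{{\mathrm{FS}}}
\newcommand{\NA}{^{\mathrm{NA}}}
\newcommand{\db}{\bar\partial}
\renewcommand{\epsilon}{\varepsilon}

\title{A Yau--Tian--Donaldson theorem for adjoint Fano foliated structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an algebraically integrable adjoint Fano foliated structure is $t$-K-polystable if and only if it carries an adjoint K\"ahler--Einstein metric, and that this metric is unique up to automorphisms. The equation is $(1-t)\Ric(\omega)+t\Ric_\F(\omega)=\omega$, with a correction by the Bergman kernels of the leaves. The correction vanishes when the general leaf has no non-constant square-integrable holomorphic function. We also solve the uncorrected equation on every $t$-K-polystable structure. As applications, we obtain a Matsushima theorem and the equivalence of $t$-K-stability with uniform $t$-K-stability.
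\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

K-stability of Fano varieties governs both their moduli and their canonical metrics. By the solution of the Yau--Tian--Donaldson conjecture, a klt Fano variety has a K\"ahler--Einstein metric exactly when it is K-polystable. This is due to \cite{CDS15,Tia15,Ber16} in the smooth case, and to \cite{Ber16,LTW22,Li22,LXZ22} in general.

Papazachariou \cite{Pap26a} extended K-stability to adjoint Fano foliated structures. These are triples $(X,\F,t)$, with $\F$ an algebraically integrable foliation and $t\in(0,1)$ rational, such that
\[
L:=-tK_\F-(1-t)K_X
\]
is ample. He showed that $t$-K-semistable structures are klt \cite{Pap26b}, and he established $\Theta$-reductivity, $S$-completeness and, for $t$-K-polystable structures, reductivity of the automorphism group \cite{Pap26c}. These results are algebraic. To our knowledge, no canonical metric has been attached to $t$-K-stability. In this paper we find such a metric and prove the corresponding Yau--Tian--Donaldson theorem.

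Let $n=\dim X$, and let $f:X\dashrightarrow Z$ be a rational map whose general fibres are the closures of the leaves. A volume form $\omega^n$ disintegrates into the measure $f_*\omega^n$ and a family of probability measures on the leaves. This family is a metric on $-K_\F$, with curvature $\Ric_\F(\omega):=\Ric(\omega)-f^*\Ric(f_*\omega^n)$. For $\omega\in c_1(L)$ we consider the equation
\begin{equation}\label{eq:KE}
(1-t)\Ric(\omega)+t\Ric_\F(\omega)=\omega .
\end{equation}
Put $p=1/(1-t)$. A metric $\phi$ on $L$ defines a volume form $e^{-\phi}$ on each leaf, with values in the $(1-t)$-densities on $Z$. Let $\rho_\phi$ be its total mass. By a solution of \eqref{eq:KE} we mean $\omega=dd^c\phi$, where $\phi$ is bounded and psh and $\MA(\phi)=c\,e^{-\phi}\rho_\phi^{p-1}$ for a constant $c$. This is the Euler--Lagrange equation of
\[
\bD(\phi)=-\frac1p\log\int_Z\rho_\phi^{\,p}-\bE(\phi),
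\]
where $\bE$ is the Monge--Amp\`ere energy.

The leaves may pass through base points of $f$, and may then carry non-constant holomorphic functions that are square-integrable for $e^{-\phi}$. On a general leaf these functions form a space of finite dimension $h\ge1$. Let $B_\phi$ be its Bergman kernel, and let $\T_\phi$ be the Berezin transform, an averaging operator along the leaves (see Section \ref{sec:bergman}). We call $dd^c\phi$ an \emph{adjoint K\"ahler--Einstein metric} if $\phi$ is bounded and psh and
\begin{equation}\label{eq:KEB}
\MA(\phi)=(1-t)\mu_\phi+t\,\T_\phi^*\mu_\phi,
\qquad
\mu_\phi:=\frac{e^{-\phi}B_\phi^{1-p}}{\int_Xe^{-\phi}B_\phi^{1-p}} .
\end{equation}
If $h=1$, then $B_\phi=1/\rho_\phi$ and $\T_\phi^*\mu_\phi=\mu_\phi$, so \eqref{eq:KEB} is \eqref{eq:KE}. This is the case whenever $f$ is a morphism near its general fibre. If $\F=T_X$, both equations are the K\"ahler--Einstein equation.

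Let $G=\Aut^0(X,\F)$, and let $d_G(\phi)$ be the $d_1$-distance from a fixed metric to the orbit of $\phi$ under $G$ and the additive constants.

\begin{theorem}[Yau--Tian--Donaldson correspondence. See Theorems \ref{thm:converse} and \ref{thm:coercive}]\label{thm:main}
Let $(X,\F,t)$ be a klt adjoint Fano foliated structure. The following are equivalent:
\begin{enumerate}
\item $(X,\F,t)$ is $t$-K-polystable;
\item $(X,\F,t)$ admits an adjoint K\"ahler--Einstein metric;
\item $\bD$ is $G$-invariant, and $\bD\ge\epsilon\,d_G-C$ for some $\epsilon,C>0$.
\end{enumerate}
The metric has continuous potentials and is unique up to the action of $G$.
\end{theorem}

\begin{theorem}[The uncorrected equation. See Section \ref{sec:proofs}]\label{thm:main2}
If $(X,\F,t)$ is $t$-K-polystable, then \eqref{eq:KE} has a solution with continuous potentials. If $h=1$, the converse holds and the solution is unique up to $G$. If $X$ is smooth and $\F$ is induced by a contraction $f:X\to Z$, the solution is a smooth K\"ahler metric over the regular values of $f$.
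\end{theorem}

\begin{corollary}[See Section \ref{sec:proofs}]\label{cor:main}
If $(X,\F,t)$ is $t$-K-polystable, then $G$ is the complexification of the stabiliser in $G$ of an adjoint K\"ahler--Einstein metric. Moreover, $(X,\F,t)$ is $t$-K-stable if and only if it is uniformly $t$-K-stable.
\end{corollary}

The first statement gives a new proof of the reductivity theorem of \cite{Pap26c}. Our results have three limitations. Algebraic integrability, which is also the standing assumption of \cite{Pap26c}, is used throughout. We do not know whether a solution of \eqref{eq:KE} forces polystability when $h>1$. Finally, we prove smoothness only in the case stated above.

The main new ingredient is that $\phi+(p-1)\log B_\phi$ is a psh metric on $-K_X$. This follows from the theorem of Berndtsson and P\u aun \cite{BP08}, and we use it twice. First, it gives a functional $\bD_B$ which is convex along geodesics and differs from $\bD$ by a bounded amount. Second, it turns boundaries of the foliated structure into complements of $X$. This lets us apply the theorems of Birkar \cite{Bir19} and Liu--Xu--Zhuang \cite{LXZ22} without running a foliated MMP.

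The rest of the proof adapts known methods. The equality case in the convexity theorem follows Berndtsson \cite{Bnd15}, with an extra argument to show that the resulting vector field preserves $\F$. The deduction of polystability follows Berman \cite{Ber16}. The destabilising ray comes from Berman--Boucksom--Jonsson \cite{BBJ21}, its analysis by Legendre transforms from \cite{RWN14,DZ24}, and the treatment of automorphisms from \cite{DR17,Li22}. The use of bounded families of lc places is due to Blum--Liu--Xu \cite{BLX22}.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} fixes notation and states the analytic results we use. Section \ref{sec:bergman} studies leafwise integrals and Bergman kernels. Section \ref{sec:convex} proves convexity, uniqueness, and that existence implies polystability. Section \ref{sec:complements} contains the algebraic arguments, and Section \ref{sec:coercive} proves coercivity. Section \ref{sec:proofs} deduces the main theorems and gives examples.

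\section{Preliminaries}\label{sec:prelim}

We work over $\C$. The letters $C$ and $\epsilon$ denote positive constants which may change from line to line.

\subsection{Adjoint foliated structures}
As in \cite{Pap26c}, $X$ is normal and projective, $\F$ is algebraically integrable, and $K_X$ and $K_\F$ are $\Q$-Cartier. We put $N_\F=K_\F-K_X$ and $V=L^n$, so that $-K_X=L+tN_\F$. The mixed log discrepancy of a prime divisor $E$ over $X$ is
\[
A(E)=(1-t)A_X(E)+t\bigl(a(E,\F)+\epsilon_\F(E)\bigr),
\]
where $A_X$ is the usual log discrepancy, and $\epsilon_\F(E)$ is $0$ if $E$ is invariant and $1$ otherwise. We extend $A$ homogeneously to multiples of $\ord_E$. Throughout we assume that $(X,\F,t)$ is klt, that is, $A>0$. This is automatic for $t$-K-semistable structures \cite[Theorem 1.2(3)]{Pap26b}.

The number $a(E,\F)+\epsilon_\F(E)$ is the pole order along $E$ of a local generator of $\det T_\F$, measured in a logarithmic frame. A logarithmic frame on a log smooth model stays logarithmic under toroidal blow-ups. Hence, for the monomial valuations $v_\alpha$ at a stratum of such a model,
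\begin{equation}\label{eq:PL}
A(v_\alpha)=(1-t)A_X(v_\alpha)-t\,v_\alpha(\mathfrak c),
\end{equation}
where $\mathfrak c$ is the fractional $\Q$-ideal generated by the coefficients of that generator. So $A(v_\alpha)$ is convex and piecewise rational linear in $\alpha$, and \eqref{eq:PL} defines it for irrational $\alpha$.

We write metrics additively, and fix a Fubini--Study metric $\phi_\fs$ on $L$. For a psh metric $\phi$ and a divisorial valuation $v$, we write $v(\phi)$ for the generic Lelong number, normalised by $v(\log|g|^2)=v(g)$. An \emph{algebraic metric} is one of the form
\begin{equation}\label{eq:alg}
\phi=\frac cm\log\sum_i|\sigma_i|^2+(1-c)\phi_\fs,
\qquad \sigma_i\in H^0(X,mL),\quad c\in[0,1)\cap\Q .
\end{equation}
We set $A_\phi(v)=A(v)-v(\phi)$, and we call $\phi$ \emph{klt} if $A_\phi>0$.

By \cite[Theorem 1.1]{ADK13}, an algebraic metric $\phi$ has a \emph{toroidal model}. This consists of a resolution $\pi:Y\to X$ and a toroidal morphism $f:(Y,\Sigma)\to(Z,\Sigma_Z)$ of log smooth projective pairs, with connected fibres, which induces $\F$. The map $\pi$ is an open embedding outside $\Sigma=\sum E_i$, and the base ideal of the $\sigma_i$ is principal on $Y$ and cosupported in $\Sigma$. We put $a_i=A_\phi(E_i)$.

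\begin{lemma}\label{lem:tor}
On a toroidal model,
\begin{equation}\label{eq:tor}
K_Y+\Sigma-tf^*(K_Z+\Sigma_Z)=-\pi^*L+\sum A(E_i)E_i ,
\end{equation}
and $A_\phi(v)\ge\sum a_iv(E_i)+(1-t)A_{Y,\Sigma}(v)$ for all divisorial $v$. In particular, $\phi$ is klt if and only if all $a_i>0$, and then $A_\phi\ge\epsilon A_Y$.
\end{lemma}

\begin{proof}
The kernel of $T_Y(-\log\Sigma)\to f^*T_Z(-\log\Sigma_Z)$ is a subbundle inducing $\F$. This gives \eqref{eq:tor}. A generator of its determinant pairs to a unit with some wedge product of forms $dx_i/x_i$. Such a product is logarithmic along every divisor over $Y$, so the generator has non-negative pole order along each of them. This gives the inequality.
\end{proof}

Unless stated otherwise, $Y$ is a fixed toroidal model of $\phi_\fs$.

\subsection{K-stability}
A normal ample test configuration $(\X,\cL)$ of $(X,L)$ carries the saturated transform $\F_\X$ of the product foliation. Following \cite{Pap26a,Pap26c}, we put
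\[
\DF(\X,\cL)=\frac1V\Bigl(\frac n{n+1}\bar\cL^{n+1}+\bigl((1-t)K_{\bar\X/\PP^1}+tK_{\F_{\bar\X}}\bigr)\cdot\bar\cL^n\Bigr).
\]
The structure is \emph{$t$-K-semistable} if always $\DF\ge0$. It is \emph{$t$-K-polystable} if, in addition, $\DF=0$ only for products, that is, for configurations induced by one-parameter subgroups of $G$. It is \emph{$t$-K-stable} if $\DF>0$ for all non-trivial configurations, and \emph{uniformly $t$-K-stable} if $\DF\ge\epsilon J\NA$ for a fixed $\epsilon>0$.

Write $\X_0=\sum b_EE$, and use the notation of \cite{BHJ17}:
\[
v_E=b_E^{-1}\ord_E|_{\C(X)},\quad
\varphi(v_E)=b_E^{-1}\ord_E(\cL-L),\quad
c_E=\frac{b_E\,E\cdot\cL^n}{V},\quad
\bE\NA=\frac{\bar\cL^{n+1}}{(n+1)V}.
\]
Then $\sum c_E=1$. The mixed log discrepancy of $E$ over $X\times\mathbb A^1$ is $b_E(A(v_E)+1-t)$; see \cite[\S4]{Pap26c}. Substituting this in the definition gives
\begin{equation}\label{eq:DF}
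\DF=\sum_Ec_E\bigl(A(v_E)+\varphi(v_E)\bigr)-\bE\NA+\frac{1-t}V(\X_0-\X_{0,\mathrm{red}})\cdot\cL^n .
\end{equation}

Let $S(v)=V^{-1}\int_0^\infty\vol(L;v\ge x)\,dx$ and $\beta(v)=A(v)-S(v)$. If the filtration of the section ring of $L$ by $\ord_E$ is finitely generated, it defines a normal test configuration with integral central fibre, $\varphi(\ord_E)=0$ and $\bE\NA=S(E)$ \cite{Fuj19}. By \eqref{eq:DF}, this configuration has $\DF=\beta(E)$.

\subsection{Pluripotential theory}
Let $\cE$ be the space of psh metrics of finite energy on $L$. We normalise $\MA(\phi)$ to have mass one and $\bE$ by $\bE(\phi_\fs)=0$. A \emph{psh path} $(\phi_s)$ is a family for which $\Phi(x,\tau)=\phi_{\tau+\bar\tau}(x)$ is psh. We use the following facts.

\begin{enumerate}
\item[(P1)] \cite{BBGZ13,BBEGZ19,Dar17}. The space $(\cE,d_1)$ is a metric space on which automorphisms of the line bundle act isometrically. We have $d_1(\phi,\psi)=\bE(\psi)-\bE(\phi)$ if $\phi\le\psi$, and $\sup(\phi-\phi_\fs)\le Cd_1(\phi_\fs,\phi)+C$. The energy is convex along psh paths. Two bounded metrics are joined by a unique bounded psh path along which $\bE$ is affine. This \emph{geodesic} is Lipschitz in $s$ and has constant $d_1$-speed.

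\item[(P2)] \cite{BBEGZ19,Dar17}. A $d_1$-bounded sequence has a subsequence with an $L^1$-limit $\phi\in\cE$. Along it, $\limsup\bE(\phi_j)\le\bE(\phi)$, and $e^{\phi_\fs-\phi_j}$ converges in $L^q(Y)$ for every $q<\infty$. If $\bE(\phi_j)\to\bE(\phi)$, then $d_1(\phi_j,\phi)\to0$.

\item[(P3)] \cite{Dem12}. On a resolution $Y$ of $X$, every psh metric $\psi$ satisfies $v(\psi)-A_Y(v)\le v(\J(\psi))\le v(\psi)$. There are an integer $k$ and an effective divisor $H$ on $Y$ with the following property. If $\psi$ is a psh metric on a Cartier divisor $M$ on $X$, then $\J(\psi)\cdot\mathcal O_Y(-H)$ is the base ideal on $Y$ of a subsystem of $|M+kL|$.

\item[(P4)] \cite[\S6]{RWN14}, \cite[\S3]{DZ24}. For a divisorial valuation $v$, let $\psi^v_s$ be the regularised supremum of $\psi+s\,v(\psi)$ over all psh metrics $\psi\le\phi_\fs$. Then $\bE(\psi^v_s)=s\,S(v)$.

\item[(P5)] \cite{Ber16,BHJ19}. Given a normal test configuration and a continuous psh metric $\phi$, there is a geodesic ray $(\phi_s)$ from $\phi$ which defines a bounded metric on $\cL$ near $\X_0$. Here $s=-\log|\zeta|^2$, with $\zeta$ the coordinate on $\mathbb A^1$. Along this ray $\bE$ has slope $\bE\NA$, and $\sup(\phi_s-\phi_\fs)-\bE(\phi_s)$ has slope $J\NA$ at infinity.
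\end{enumerate}

\section{Leafwise integrals and Bergman kernels}\label{sec:bergman}

Let $X^\circ$ be the locus where $X$ and $\F$ are regular. Its complement has codimension at least two. A \emph{foliated chart} has coordinates $(y,w)$ in which the plaques are the level sets of $w$. In such a chart we trivialise $L$ by $\partial_y\otimes\partial_w^{1-t}$, where $\partial_y$ and $\partial_w$ denote top wedge products. For a metric $\phi$ on $L$, the expression $e^{-\phi}|dy|^2|dw|^{2(1-t)}$ does not depend on the chart.

Let $U\subset Y\setminus\Sigma$ be a dense Zariski open set, with fibres $U_z$ over $Z$. For a measurable metric $\phi\le\phi_\fs+C$ we put $\rho_\phi(z)=\int_{U_z}e^{-\phi}$. Then $\rho_\phi^{\,p}$ is a measure on $Z$. Let $\mathcal H_z(\phi)$ be the space of holomorphic functions on $U_z$ which are square-integrable for $e^{-\phi}$. By \eqref{eq:tor}, for general $z$,
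\[
\mathcal H_z(\phi)\subset\mathcal H_z(\phi_\fs)=H^0\Bigl(Y_z,\sum\bigl(\lceil A(E_i)\rceil-1\bigr)E_i\Bigr).
\]
The dimension of the last space is $h$. Let $B_\phi(x,x')$ be the reproducing kernel of $\mathcal H_z(\phi)$, so that
\[
B_\phi(x):=B_\phi(x,x)=\sup_{g\in\mathcal H_z(\phi)}\frac{|g(x)|^2}{\int_{U_z}|g|^2e^{-\phi}} .
\]
Shrinking $U$ does not change these objects for general $z$. The function $\log B_\phi$ is a metric on $(1-t)N_\F$, so
\[
\Psi_\phi:=\phi+(p-1)\log B_\phi
\]
is a metric on $-K_X$. The \emph{Berezin measure} of $x$ is the probability measure
\[
b_{\phi,x}=\frac{|B_\phi(x,\cdot)|^2}{B_\phi(x)}\,e^{-\phi}
\]
on the leaf through $x$. Its support is the closure of that leaf. We set $\T_\phi g(x)=\int g\,db_{\phi,x}$, and we let $\T^*_\phi$ be the dual operator on measures. Finally we define
\[
\bL(\phi)=-\frac1p\log\int_Z\rho_\phi^{\,p},\qquad
\bL_B(\phi)=-\frac1p\log\int_Xe^{-\Psi_\phi},
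\]
and $\bD=\bL-\bE$, $\bD_B=\bL_B-\bE$. Both $\bL$ and $\bL_B$ are increasing and commute with the addition of constants. We abbreviate $\rho_{\phi_\fs}$ and $B_{\phi_\fs}$ to $\rho_\fs$ and $B_\fs$.

\subsection{Estimates}
Near a point of a toroidal model there are coordinates $x_1,\dots,x_n$ in which $f$ is the restriction of a surjective homomorphism of tori. The divisor $\Sigma$ is $x_1\cdots x_r=0$, and the other coordinates stay in a compact subset of $\C^*$. In these coordinates we use the Haar measures as frames.

\begin{lemma}\label{lem:est}
Let $\phi$ be a klt algebraic metric. On a toroidal model,
\[
e^{-\phi}\asymp\prod_{i\le r}|x_i|^{2a_i},\qquad \rho_\phi\le C\prod_j|z_j|^\epsilon,
\]
where the $z_j$ are local equations of the components of $\Sigma_Z$. In particular $\bL(\phi)>-\infty$. Moreover, the measure $\nu:=B_\fs e^{-\phi_\fs}\rho_\fs^{\,p}$ has a density in $L^{1+\epsilon}(Y)$.
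\end{lemma}

\begin{proof}
The first estimate is \eqref{eq:tor}. Write $\prod|x_i|^{2a_i}$ as a product of two equal factors. One factor is at most $C\prod|z_j|^\epsilon$. The other decays exponentially in the variables $\log|x_i|$, so its integrals over the cosets of the kernel of $f$ are uniformly bounded. This gives the second estimate.

Now let $\phi=\phi_\fs$. Let $x'$ be the coordinates defining the horizontal components of $\Sigma$, and $x''$ the others. Locally, a fibre is the product of a polydisc in $x'$ and a coset in $x''$. If $g\in\mathcal H_z(\phi_\fs)$, then $g\prod_{\mathrm{hor}}x_i^{\lceil a_i\rceil-1}$ is holomorphic in $x'$. Apply the mean value inequality to it on the product of this polydisc and a ball of fixed radius in the coordinates $\log x''$. We obtain
\[
B_\fs e^{-\phi_\fs}\le C\prod_{\mathrm{hor}}|x_i|^{2(a_i-\lceil a_i\rceil+1)},
\]
and all the exponents are positive. Each vertical component of $\Sigma$ maps into $\Sigma_Z$. Hence $\nu$ is at most $C\prod_{i\le r}|x_i|^\epsilon$ times the Haar measure.
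\end{proof}

For a function $g\ge0$ we consider the mixed norm
\[
\|g\|=\Bigl(\int_Z\Bigl(\int_{U_z}ge^{-\phi_\fs}\Bigr)^p\Bigr)^{1/p}.
\]
Thus $\bL(\phi)=-\log\|e^{\phi_\fs-\phi}\|$. H\"older's inequality and Lemma \ref{lem:est} give, for $0\le\theta\le1$ and some $q_0<\infty$,
\begin{equation}\label{eq:holder}
\|g_1^{1-\theta}g_2^\theta\|\le\|g_1\|^{1-\theta}\|g_2\|^\theta,
\qquad
\|g\|\le\Bigl(\int g^pe^{-\phi_\fs}\rho_\fs^{p-1}\Bigr)^{1/p}\le C\|g\|_{L^{q_0}(Y)} .
\end{equation}

\begin{lemma}\label{lem:compare}
On $\cE$ we have $\bL\le\bL_B\le\bL+t\log h$. Both functionals are continuous for the $L^1$-topology on $d_1$-bounded sets. For a bounded function $g$,
\[
\frac d{d\delta}\Big|_{0}\bL_B(\phi+\delta g)=\int\bigl((1-t)g+t\,\T_\phi g\bigr)\,d\mu_\phi,
\qquad
\frac d{d\delta}\Big|_{0}\bL(\phi+\delta g)=\frac{\int ge^{-\phi}\rho_\phi^{p-1}}{\int\rho_\phi^{\,p}} .
\]
\end{lemma}

\begin{proof}
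Testing with the constant function gives $\rho_\phi B_\phi\ge1$. The mean of $\rho_\phi B_\phi$ for the probability measure $e^{-\phi}/\rho_\phi$ on a leaf is $\dim\mathcal H_z(\phi)\le h$. By Jensen's inequality,
\[
h^{1-p}\rho_\phi^{\,p}\le\int_{U_z}e^{-\Psi_\phi}\le\rho_\phi^{\,p},
\]
which is the first claim.

Continuity of $\bL$ follows from (P2) and \eqref{eq:holder}. If $\phi_j\to\phi$, then $e^{\phi_\fs-\phi_j}$ converges in $L^1(\nu)$. After passing to a subsequence, the Gram matrices of $\mathcal H_z(\phi_\fs)$ for the weights $e^{-\phi_j}$ therefore converge for almost every $z$. So $e^{-\Psi_{\phi_j}}\to e^{-\Psi_\phi}$ almost everywhere. These measures are dominated by $e^{-\phi_j}\rho_{\phi_j}^{p-1}$, which converge in $L^1$. Hence $\bL_B$ is continuous.

Differentiating the inverse Gram matrix shows that the derivative of $\log B_{\phi+\delta g}$ is $\T_\phi g$. The difference quotients are bounded by $\sup|g|$, and the two formulas follow.
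\end{proof}

\begin{proposition}\label{prop:EL}
A minimiser of $\bD_B$ on $\cE$ is continuous and solves \eqref{eq:KEB}. A minimiser of $\bD$ on $\cE$ is continuous and solves \eqref{eq:KE}.
\end{proposition}

\begin{proof}
Let $\phi$ minimise $\bD_B$, let $g$ be continuous, and let $P$ denote the psh envelope. Since $\bL_B$ is increasing, $\bL_B(\phi+\delta g)-\bE(P(\phi+\delta g))$ is minimal at $\delta=0$. The derivative of $\bE(P(\phi+\delta g))$ at $0$ is $\int g\MA(\phi)$ by \cite[Lemma 4.2]{BBGZ13}. So Lemma \ref{lem:compare} gives \eqref{eq:KEB}. The case of $\bD$ is the same.

By the reproducing property and $\rho_\phi B_\phi\ge1$, the right-hand side of either equation is at most
\[
C\,B_\phi e^{-\phi}\rho_\phi^{\,p}\le C\,e^{\phi_\fs-\phi}(\rho_\phi/\rho_\fs)^p\,\nu .
\]
The function $e^{\phi_\fs-\phi}$ lies in every $L^q(\nu)$ by (P2). So does $\rho_\phi/\rho_\fs$, by Jensen's inequality on the leaves and the identity $f_*\nu=h\rho_\fs^{\,p}$. Hence $\MA(\phi)$ has a density in $L^{1+\epsilon}(Y)$. Since $L$ is ample, this implies that $\phi$ is continuous \cite{EGZ09,CGZ13}.
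\end{proof}

\subsection{Positivity}

\begin{proposition}\label{prop:psh}
\begin{enumerate}
\item Let $\Phi$ be a bounded psh metric on $L$ over $X\times\Omega$, where $\Omega\subset\C$ is open. Then $\log B_\Phi$ agrees almost everywhere with a psh metric on $(1-t)N_\F$ over $X\times\Omega$. If $\Phi$ is smooth, then $\log B_\Phi$ is smooth on $U\times\Omega$, for a suitable $U$ independent of $\Phi$.
\item Let $\phi$ be a klt algebraic metric with toroidal model $Y'$. Then $\log B_\phi$ extends to a psh metric on $X$, and every prime divisor $E$ over $X$ satisfies
\[
\epsilon A_{Y'}(E)\le A_X(E)-\ord_E(\Psi_\phi)\le p\,A_\phi(E).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M=\sum(\lceil A(E_i)\rceil-1)E_i$. Work over a small ball in $Z\setminus\Sigma_Z$ on which $h^0(Y_z,M)=h$. By \eqref{eq:tor}, over this ball
\[
M-K_{Y/Z}\sim_\Q\pi^*L+\sum\bigl(\lceil A(E_i)\rceil-A(E_i)\bigr)E_i .
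\]
So $\Phi$ induces a psh metric on $M-K_{Y/Z}$, whose $L^2$ sections on the fibres form the spaces $\mathcal H_z$. The relative Bergman kernel of an adjoint bundle with a psh metric, on a smooth projective family, is psh \cite{BP08,PT18}. Hence $\log B_\Phi$ is psh on $U\times\Omega$, up to a null set. If $\Phi$ is smooth, so are the Gram matrices, because $\Sigma$ has relative normal crossings over the ball.

In a foliated chart of $X^\circ$, the mean value inequality on the plaques gives $B_\Phi\le C$. So $\log B_\Phi$ extends to a psh metric over $X^\circ$, and then over $X$ by normality. This proves (1), and the same argument proves the first claim in (2).

By Lemma \ref{lem:est}, $e^{-\Psi_\phi}\le e^{-\phi}\rho_\phi^{p-1}$ is at most $C\prod|x_i|^{2a_i}$ times the Haar measure. This gives the left inequality.

For the right inequality, take a foliated chart at a general point of $E=\{x=0\}$ on a smooth model, and put $a=A_\phi(E)$. If $E$ is invariant, we may take $x$ constant on the plaques. Then $e^{-\phi}\asymp|x|^{2(a-1+t)}$, and the mean value inequality gives $B_\phi\le C|x|^{-2(a-1+t)}$. If $E$ is not invariant, then $e^{-\phi}\asymp|x|^{2(a-1)}$. The mean value inequality, with radius $|x|/2$ in the $x$-direction, gives $B_\phi\le C|x|^{-2a}$. In both cases $e^{-\Psi_\phi}\ge\epsilon|x|^{2(pa-1)}$, which is the claim.
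\end{proof}

\section{Convexity and uniqueness}\label{sec:convex}

\subsection{Convexity}
We take $U=\{\sigma\ne0\}$ for a suitable section $\sigma$ of a multiple of $L$. Scale $\sigma$ so that $T=-\log|\sigma|^2_{\phi_\fs}\ge3$. For small $\epsilon$, the metric $\hat\phi=\phi_\fs+\epsilon/\log T$ is bounded, and
\[
\hat\omega:=dd^c\hat\phi\ge\tfrac12dd^c\phi_\fs+\epsilon'\,\frac{dT\wedge d^cT}{(T\log T)^2}.
\]
So $\hat\omega$ is a complete K\"ahler metric on $U$.

\begin{proposition}\label{prop:convex}
Let $(\phi_s)_{0\le s\le1}$ be a bounded psh path which is Lipschitz in $s$, and put $\mu_s=\mu_{\phi_s}$. Then $\bL_B(\phi_s)$ is convex.

Suppose that it is affine. Then there are holomorphic vector fields $\Xi_s$ on $X$, with lifts to $L$, depending on $s\in(0,1)$ in a locally square-integrable way, such that the following hold. The lift of $\Xi_s$ satisfies $\partial_s\phi_s=\Xi_s\phi_s$, and for every smooth function $g$ on $X$,
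\begin{equation}\label{eq:transport}
\frac d{ds}\int g\,d\mu_s=-\int\bar\Xi_s(g)\,d\mu_s .
\end{equation}
\end{proposition}

Here $\partial_s\phi_s=\Xi_s\phi_s$ means that $\partial_sR_s=\Xi_sR_s$, where $R_s$ is the norm function defined by $\phi_s$ on the dual of a Cartier multiple of $L$.

\begin{proof}
\emph{Step 1: smooth paths.} Suppose that the path is smooth. Write $\Psi=\Psi_{\phi_s}$, $\mu=\mu_s$ and $w=\dot\Psi-\int\dot\Psi\,d\mu$. The Gram matrices show that $|\dot\Psi|\le p\sup|\dot\phi|$ and that $\ddot\Psi$ is bounded. So $Q(s)=p\,\bL_B(\phi_s)$ satisfies
\[
Q''=\int\ddot\Psi\,d\mu-\int w^2d\mu .
\]

Regard functions on $U$ as $(n,0)$-forms with values in $(-K_U,\Psi)$. We have $\mu\ge\epsilon\,d\mathrm{vol}$ locally on $X^\circ$, because $B_\phi$ is bounded above. Hence holomorphic functions in $L^2(U,\mu)$ extend to $X$ and are constant. So $w$ is orthogonal to $\ker\db$.

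The metric $\hat\phi+(p-1)\log B_{\phi_s}$ differs from $\Psi$ by a bounded function, and its curvature is at least $\hat\omega$. By the H\"ormander--Demailly theorem \cite{Dem12}, every $\db$-closed $L^2$ form of type $(n,1)$ is $\db$-exact, with an estimate depending only on $\sup|\phi_s-\hat\phi|$. By duality there is a unique $\db$-closed $(n,1)$-form $\alpha$ with $\db^*\alpha=w$, and its norm is at most $C\|w\|_{L^2(\mu)}$. It is smooth and depends continuously on $s$. Let $\Xi$ be the $(1,0)$-vector field corresponding to $\alpha$ under $\hat\omega$. Then
\begin{equation}\label{eq:div}
\int|\Xi|^2_{\hat\omega}\,d\mu\le C\int w^2d\mu,
\qquad
\int\bar\Xi(g)\,d\mu=\int gw\,d\mu\quad\text{for }g\in\operatorname{Dom}\db .
\end{equation}
The second identity gives \eqref{eq:transport}. The Bochner--Kodaira identity on the complete manifold $U$ gives
\[
\int\partial\db\Psi(\Xi,\bar\Xi)\,d\mu+\int|\db\Xi|^2_{\hat\omega}\,d\mu\le\int w^2d\mu .
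\]

By Proposition \ref{prop:psh}, $\partial\db\Psi\ge\partial\db\Phi\ge0$ on the product of $U$ and the strip. In particular $|\bar\Xi(w)|^2\le\ddot\Psi\cdot\partial\db\Psi(\Xi,\bar\Xi)$, so $\bar\Xi(w)$ is integrable. Apply \eqref{eq:div} to $w$ times cut-off functions whose gradients tend uniformly to zero. This gives $\int\bar\Xi(w)\,d\mu=\int w^2d\mu$. Now put $W=\partial_\tau-\Xi$, and integrate
\[
\partial\db\Psi(W,\bar W)=\ddot\Psi-2\operatorname{Re}\bar\Xi(w)+\partial\db\Psi(\Xi,\bar\Xi).
\]
We obtain
\begin{equation}\label{eq:second}
Q''\ge\int\partial\db\Phi(W,\bar W)\,d\mu+\int|\db\Xi|^2_{\hat\omega}\,d\mu\ge0 .
\end{equation}

\emph{Step 2: approximation.} In general, $\hat\phi_\lambda=\inf_{0<s<1}(\phi_s-\lambda s)$ is bounded, and it is psh by Kiselman's minimum principle. We have $\phi_s=\sup_{|\lambda|\le C}(\hat\phi_\lambda+\lambda s)$, and restricting $\lambda$ to a fine finite net changes the supremum by a uniformly small amount. Each $\hat\phi_\lambda$ is a decreasing limit of smooth psh metrics \cite{CGZ13}. Taking regularised maxima, we obtain smooth psh paths $\phi^k_s$ which are uniformly bounded, are uniformly Lipschitz in $s$, and converge to $\phi_s$ in $L^1$. The corresponding convex functions $Q_k$ converge to $Q$ by Lemma \ref{lem:compare}. So $Q$ is convex.

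\emph{Step 3: the equality case.} Suppose that $Q$ is affine. Then $\int Q_k''\,ds\to0$ on compact subintervals of $(0,1)$. The measures $\mu^k_s$ are uniformly comparable to $\mu_{\phi_\fs}$ and converge to $\mu_s$. By \eqref{eq:div}, a subsequence of the fields $\Xi^k$ converges weakly in $L^2$ to some $\Xi$, and \eqref{eq:transport} passes to the limit. By \eqref{eq:second}, $\db\Xi^k\to0$ in $L^2_{\mathrm{loc}}$. So for almost every $s$ the field $\Xi_s$ is holomorphic on $U$. It is locally square-integrable on $X^\circ$, so it extends to $X$.

In a local frame of $L$ we have
\[
\partial_{\bar x_j}\bigl(\dot\phi^k-\Xi^k(\phi^k)\bigr)=\partial\db\Phi^k(W^k,\partial_{\bar x_j})-(\partial_{\bar x_j}\Xi^k)(\phi^k).
\]
The first term on the right tends to $0$ in $L^1_{\mathrm{loc}}$, by \eqref{eq:second} and the Cauchy--Schwarz inequality. So does the second, since uniformly bounded psh functions have gradients bounded in $L^2_{\mathrm{loc}}$.

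By ellipticity of $\db$, the $x$-derivatives of $\Xi^k$ are bounded in $L^2_{\mathrm{loc}}$. Write $\Xi^k(\phi^k)=\operatorname{div}(\phi^k\Xi^k)-\phi^k\operatorname{div}\Xi^k$. Since $\phi^k\to\phi$ strongly in $L^2$, this shows that $\Xi^k(\phi^k)\to\Xi(\phi)$ as distributions. Hence $\dot\phi_s-\Xi_s(\phi_s)$ is holomorphic on $U$ for almost every $s$. It is locally square-integrable on $X^\circ$, so it extends. These local holomorphic functions define the required lift of $\Xi_s$.
\end{proof}

\begin{corollary}\label{cor:min}
A bounded psh metric solves \eqref{eq:KEB} if and only if it minimises $\bD_B$ on $\cE$.
\end{corollary}

\begin{proof}
One direction is Proposition \ref{prop:EL}. Let $\phi$ be a solution, and let $(\phi_s)$ be a bounded geodesic from $\phi$. The quotients $(\phi_s-\phi)/s$ converge boundedly to some $g$. The computation in Lemma \ref{lem:compare} shows that $\bL_B(\phi_s)$ has derivative $\int g\MA(\phi)$ at $0$. Also $\bE(\phi_s)-\bE(\phi)\le\int(\phi_s-\phi)\MA(\phi)$. So the convex function $\bD_B(\phi_s)$ has non-negative derivative at $0$. Thus $\phi$ minimises $\bD_B$ among bounded metrics, and on $\cE$ by approximation.
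\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{thm:unique}
Let $(\phi_s)$ be a bounded geodesic consisting of minimisers of $\bD_B$. Then there is a holomorphic vector field $\xi$ preserving $\F$, with a lift to $L$, such that $\phi_{\tau+\bar\tau}=(e^{\tau\xi})^*\phi_0$.
\end{theorem}

\begin{proof}
Since $\bE$ is affine along the geodesic, so is $\bL_B$. Let $\Xi_s$ be as in Proposition \ref{prop:convex}. Fix an interior time $s_0$. The automorphisms of the line bundle that preserve $\phi_{s_0}$ form a compact group $\mathbb K$, with Lie algebra $\mathfrak k$.

The real part of the equation $\partial_s\phi_s=\Xi_s\phi_s$ shows that $\phi_s=g_s^*\phi_{s_0}$, where $g_s$ is an absolutely continuous path of automorphisms. The imaginary part shows that $\dot g_sg_s^{-1}\in i\mathfrak k$. Hence $g_s\in\mathbb K^\C=\mathbb K\exp(i\mathfrak k)$. The orbits of $\phi_{s_0}$ under one-parameter groups in $\exp(i\mathfrak k)$ are geodesics. By uniqueness of geodesics, $(\phi_s)$ is such an orbit. So $\phi_{\tau+\bar\tau}=(e^{\tau\xi})^*\phi_0$ for a lifted holomorphic vector field $\xi$.

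For almost every $s$, the complex flow of $\Xi_s-\xi$ preserves $\phi_s$. It therefore lies in a compact group, and so it is trivial. Thus $\Xi_s=\xi$. Then \eqref{eq:transport} says that $\mu:=(e^{\tau\xi})_*\mu_{\tau+\bar\tau}$ does not depend on $\tau$.

It remains to show that $\xi$ preserves $\F$. Push everything forward by $e^{\tau\xi}$. The metric becomes the fixed metric $\phi_0$, and the foliation becomes $\F_\tau=(e^{\tau\xi})_*\F$. Let $B_\tau$, $b_{\tau,x}$ and $\T_\tau$ be the objects attached to $(\phi_0,\F_\tau)$. Since $\mu$ is constant and $\bL_B$ is affine, $\log B_\tau(x)$ is harmonic in $\tau$.

Let $\psi$ be a smooth psh metric on $L$ and put $g=\psi-\phi_0$. For $0<\delta<1$, the logarithm of the Bergman kernel of $(\phi_0+\delta g,\F_\tau)$ is subharmonic in $\tau$, by Proposition \ref{prop:psh}. Subtract $\log B_\tau$, divide by $\delta$ and let $\delta\to0$. We find that $\T_\tau g(x)$ is subharmonic in $\tau$, in the sense of distributions. On the other hand, each $\phi_s$ solves \eqref{eq:KEB}, so
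\[
t\int\T_\tau g\,d\mu=\int g\MA(\phi_0)-(1-t)\int g\,d\mu
\]
is independent of $\tau$. Hence $\T_\tau g(x)$ is harmonic in $\tau$ for almost every $x$.

Differences of such functions $g$ span a dense subspace of $C^0(X)$. So, for almost every $(\tau,x)$, the measure $b_{\tau,x}$ is the average of the measures $b_{\tau',x}$ over a small disc around $\tau$. These measures are positive. Therefore almost every $b_{\tau',x}$ is supported on the closure of the leaf of $\F_\tau$ through $x$. It follows that $\F_{\tau'}=\F_\tau$ for almost all nearby $\tau,\tau'$, and so $\xi$ preserves $\F$.
\end{proof}

\subsection{Existence implies polystability}

\begin{lemma}\label{lem:slope}
The ray in {\rm(P5)} satisfies $\bD(\phi_s)\le s\DF(\X,\cL)+C$.
\end{lemma}

\begin{proof}
Let $E$ be a component of $\X_0$. At a general point of $E$, choose a foliated chart $(y,w_0,w')$ for $\F_\X$ with $\zeta=w_0^{b_E}$. For fixed $\zeta\ne0$, the coordinates $(y,w')$ form a foliated chart of $X$ of fixed size. In this chart $e^{-\phi_s}\asymp|\zeta|^{2(A(v_E)+\varphi(v_E))}$. Several plaques may lie in one leaf, but since $p\ge1$ this only increases $\int\rho^p$. Hence $\bL(\phi_s)\le s(A(v_E)+\varphi(v_E))+C$. Average over $E$ with the weights $c_E$ and use \eqref{eq:DF}.
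\end{proof}

\begin{theorem}\label{thm:converse}
If $(X,\F,t)$ admits an adjoint K\"ahler--Einstein metric, then it is $t$-K-polystable, and the metric is unique up to $G$.
\end{theorem}

\begin{proof}
Uniqueness follows from Corollary \ref{cor:min}, convexity and Theorem \ref{thm:unique}. Let $\phi$ be a solution, and let $(\phi_s)$ be the ray from $\phi$ attached to $(\X,\cL)$. The function $\bD_B(\phi_s)$ is convex and minimal at $0$. By Lemmas \ref{lem:compare} and \ref{lem:slope}, it is at most $s\DF+C$. So $\DF\ge0$.

Suppose that $\DF=0$. Then $\bD_B(\phi_s)$ is constant. The proof of Lemma \ref{lem:slope} also shows that the last term of \eqref{eq:DF} vanishes, so $\X_0$ is reduced. By Theorem \ref{thm:unique}, the ray is the orbit of a vector field $\xi$ preserving $\F$.

Let $\sigma\in H^0(X,mL)$, with $m$ divisible. By normality, $\zeta^{-\lambda}\sigma$ extends to $\X$ exactly when $\sup|\sigma|^2e^{-m\phi_s}=O(e^{-\lambda s})$. Since $\X_0$ is reduced, the exponential decay rate of this supremum is an integer. So the eigenvalues of $\xi$ on $H^0(X,mL)$ are integers, and the filtration of $(\X,\cL)$ is the eigenvalue filtration. Hence $\xi$ generates a one-parameter subgroup of $G$ which induces $(\X,\cL)$.
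\end{proof}

\section{Complements and valuations}\label{sec:complements}

A \emph{complement} of $X$ is an effective $\Q$-divisor $\Gamma$ such that $(X,\Gamma)$ is lc and $K_X+\Gamma\sim_\Q0$. It is an \emph{$N$-complement} if $N(K_X+\Gamma)\sim0$.

\subsection{From foliated boundaries to complements}
The first assertion below is known; see \cite{CHL25}.

\begin{proposition}\label{prop:compl}
The variety $X$ is klt and of Fano type. For every effective $\Q$-Cartier divisor $D$ there is an integer $N$ with the following property. Let $\phi$ be a klt algebraic metric as in \eqref{eq:alg}, with $\frac cm\operatorname{div}(\sigma_i)\ge D$ for all $i$. Let $F_1,\dots,F_l$ be prime divisors over $X$ with $pA_\phi(F_j)<1/(N+1)$. Then $F_1,\dots,F_l$ are lc places of a single $N$-complement $\Gamma\ge D$.
\end{proposition}

\begin{proof}
Let $\phi_D$ be the singular metric defined by $D$. By Proposition \ref{prop:psh}(2),
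\[
\psi=\Psi_\phi-\phi_D-(1-c)\phi_\fs
\]
is a psh metric on $-K_X-D-(1-c)L$. Apply (P3) to $b\psi$ on a toroidal model of $\phi$, with $b$ large and divisible. Let $D_b$ be a general member of the resulting linear system, and let $D'\sim_\Q(1-c-k/b)L$ be a general effective $\Q$-divisor with small coefficients. Put
\[
\Gamma_0=D+b^{-1}D_b+D'\sim_\Q-K_X .
\]
The two inequalities in Proposition \ref{prop:psh}(2) and Bertini's theorem show that $(X,\Gamma_0)$ is klt and that $A_{X,\Gamma_0}(F_j)\le pA_\phi(F_j)+O(1/b)$. The case $\phi=\phi_\fs$, $D=0$ gives the first assertion.

Take $b$ so large that $A_{X,\Gamma_0}(F_j)<1/(N+1)$ for all $j$. By \cite[Corollary 1.4.3]{BCHM10}, there is a $\Q$-factorial model $X'\to X$ whose exceptional divisors are the exceptional $F_j$. The crepant pullback $\Gamma_0'$ of $\Gamma_0$ is effective and big, so $X'$ is of Fano type. Let $\Delta\le\Gamma_0'$ be the strict transform of $D$, with the coefficient of each $F_j$ raised to at least $N/(N+1)$. Run a $-(K_{X'}+\Delta)$-MMP. Since $\Delta\le\Gamma_0'$, it ends with a klt pair whose anti-log canonical divisor is nef.

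We now use \cite[Theorem 1.7]{Bir19}. Let $\mathfrak R\subset[0,1]$ be a finite set of rational numbers. The theorem gives $N=N(n,\mathfrak R)$ such that every lc pair on a variety of Fano type, with nef anti-log canonical divisor and coefficients in $\{1-r/m: r\in\mathfrak R,\ m\ge1\}$, has an $N$-complement containing its boundary. We can choose $\mathfrak R$ depending only on $D$, and we let $N$ be this integer. The complement pulls back to an $N$-complement of $X'$ containing $\Delta$. The coefficient of $F_j$ in it lies in $\frac1N\mathbb Z\cap[\frac N{N+1},1]$, so it equals $1$. Push forward to $X$.
\end{proof}

Let $N_0$ be the integer given by Proposition \ref{prop:compl} for $D=0$.

\begin{corollary}\label{cor:place}
If an algebraic metric $\phi$ is not klt, then some lc place $E$ of an $N_0$-complement satisfies $A(E)\le\ord_E(\phi)$.
\end{corollary}

\begin{proof}
Decrease $c$ in \eqref{eq:alg} to the klt threshold. By Lemma \ref{lem:tor}, the threshold is computed by a divisor $E$. Apply Proposition \ref{prop:compl} to $E$ and a slightly smaller value of $c$.
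\end{proof}

We call a divisorial valuation a \emph{product valuation} if a multiple of it defines a product test configuration. We also include the trivial valuation. Let $N_m=h^0(X,mL)$, for divisible $m$. An \emph{$m$-basis divisor} is $\frac1{mN_m}\sum\operatorname{div}(\sigma_i)$, for a basis $(\sigma_i)$ of $H^0(X,mL)$. Let $S_m(v)$ be the maximal value of $v$ on such divisors. By \cite[\S2]{BJ20}, $S_m(v)\to S(v)$, and for each $\epsilon>0$ we have $S_m\le(1+\epsilon)S$ uniformly in $v$ when $m\gg0$.

\begin{lemma}\label{lem:ss}
Let $(X,\F,t)$ be $t$-K-semistable.
\begin{enumerate}
\item If $E$ is an lc place of a complement, then $\beta(E)\ge0$. If equality holds and the structure is $t$-K-polystable, then $\ord_E$ is a product valuation.
\item Let $c<1$ be rational and $m\gg0$. For every $m$-basis divisor $D_m$, the metric $c\,\phi_{D_m}+(1-c)\phi_\fs$ is klt.
\end{enumerate}
\end{lemma}

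\begin{proof}
Since $X$ is of Fano type, $E$ appears on a model of Fano type over $X$. So its filtration is finitely generated \cite{BCHM10}, and the associated test configuration has $\DF=\beta(E)$. This proves (1). If (2) fails, Corollary \ref{cor:place} gives an lc place $E$ of a complement with $A(E)\le cS_m(E)<S(E)$. This contradicts (1).
\end{proof}

\subsection{Valuations with $\beta=0$}
We use the following form of the finite generation theorem of Liu--Xu--Zhuang \cite[Theorem 4.2]{LXZ22}. Let $(X,\Delta)$ be log Fano, and let $v$ be monomial on a log smooth model $W\to(X,\Delta)$. Suppose that $v$ is an lc place of a complement $\Delta+\Gamma$, where $\Gamma\ge0$. Suppose also that the strict transform of $\Gamma$ on $W$ contains an effective ample $\Q$-divisor whose support contains no stratum. Then the graded ring associated with $v$ and the section ring of $-K_X-\Delta$ is finitely generated.

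\begin{proposition}\label{prop:rational}
Let $(X,\F,t)$ be $t$-K-semistable. Consider a cone of monomial lc places of a complement on a log resolution. If $\beta(v_\alpha)=0$ for some $\alpha$ in this cone, then $\alpha$ is a limit of rational points $\alpha'$ of the cone with $\beta(v_{\alpha'})=0$.
\end{proposition}

\begin{proof}
Passing to a face, we may assume that $\alpha$ is non-zero and interior. Put $v=v_\alpha$. By Lemma \ref{lem:ss}, $\beta\ge0$ at the rational points of the cone.

\emph{Step 1. For every effective $D\sim_\Q L$, the valuation $v$ is an lc place of a complement containing $D/(n+2)$.}

Choose $m$-basis divisors $D_m$ compatible with both $v$ and $D$ \cite[Lemma 3.1]{AZ22}. Then $v(D_m)\to S(v)=A(v)$, and $D_m\ge d_mD$ with $d_m\to1/(n+1)$. By Lemma \ref{lem:ss}(2), we obtain klt algebraic metrics $\phi$ which satisfy the hypothesis of Proposition \ref{prop:compl} for $D/(n+2)$ and have $A_\phi(v)$ arbitrarily small.

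On the cone, $A_\phi$ is convex and $0\le A_\phi\le A$. So it is Lipschitz near $\alpha$, with a constant independent of $\phi$. Given $\epsilon>0$, Diophantine approximation \cite[Lemma 2.7]{LX18} gives integral points $\alpha_j$ and large numbers $q_j$ such that $|\alpha_j-q_j\alpha|<\epsilon$ and $\alpha$ lies in the cone spanned by the $\alpha_j$. Then
\[
A_\phi(v_{\alpha_j})\le q_jA_\phi(v)+C\epsilon .
\]
Choose $\epsilon$ first and then $\phi$. Proposition \ref{prop:compl} gives a complement $\Gamma\ge D/(n+2)$ having every $v_{\alpha_j}$ as an lc place. Since $A_{X,\Gamma}$ is convex and non-negative on the cone, it vanishes at $v$.

\emph{Step 2. The ring $\gr_vR$ is finitely generated, where $R$ is the section ring of a multiple of $L$.}

Fix a canonical divisor $K_X$, and an effective $D\sim_\Q L$ whose support contains that of $K_X$. Let $\Gamma_1\ge D/(n+2)$ be given by Step 1. For small rational $\eta>0$, the divisor $D^*=D+\eta(\Gamma_1+K_X)\sim_\Q L$ is effective and has the same support as $\Gamma_1$. So, for small rational $\delta>0$, the divisor $\Delta=\Gamma_1-\delta D^*$ satisfies
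\[
0\le\Delta\le(1-\epsilon)\Gamma_1,\qquad -K_X-\Delta\sim_\Q\delta L .
\]
In particular, $(X,\Delta)$ is log Fano.

Choose a log smooth model of $(X,\Delta)$ on which $v$ is monomial, and a general very ample divisor on it, with image $D''$ in $X$. By Step 1, $v$ is an lc place of a complement $\Gamma_2$ containing a positive multiple of $D''$. For small rational $\theta>0$, the complement $(1-\theta)\Gamma_1+\theta\Gamma_2$ contains $\Delta+\theta\Gamma_2$ and has $v$ as an lc place. The theorem of Liu--Xu--Zhuang now applies.

\emph{Step 3.} Choose homogeneous sections $\sigma_1,\dots,\sigma_l$ whose initial forms generate $\gr_vR$. For divisible $m$, some monomials in the $\sigma_i$ form a basis of $H^0(X,mL)$ compatible with $v$. Let $\sum c_i\operatorname{div}(\sigma_i)$ be a limit of the corresponding basis divisors. Then
\[
\sum c_i\,v_{\alpha'}(\sigma_i)\le S(v_{\alpha'})\le A(v_{\alpha'})
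\]
for all rational $\alpha'$ in the cone, and all three terms agree at $\alpha$. The two outer terms are piecewise rational linear. So they are linear near $\alpha$ on the smallest rational subspace $\Lambda$ containing $\alpha$. Their difference is non-negative and vanishes at $\alpha$, so it vanishes near $\alpha$ in $\Lambda$. Rational points are dense in $\Lambda$, and the result follows.
\end{proof}

We write $v\le v'$ if $v(\sigma)\le v'(\sigma)$ for all sections $\sigma$ of multiples of $L$. By (P3), this implies $v(\psi)\le v'(\psi)$ for all psh metrics $\psi$ on $L$.

\begin{proposition}\label{prop:compact}
Let $(X,\F,t)$ be $t$-K-polystable. Let $v_j$ be positive multiples of divisorial lc places of $N_0$-complements, with $A(v_j)$ bounded and $\beta(v_j)\to0$. Let $\epsilon>0$. Then, for infinitely many $j$, there are a product valuation $v'$ and a divisorial valuation $v''$ such that
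\[
v_j\le v'',\qquad v'\le v'',\qquad S(v'')\le\min\{S(v_j),S(v')\}+\epsilon .
\]
\end{proposition}

\begin{proof}
The $N_0$-complements are parametrised by a constructible subset of $|-N_0K_X|$. Stratify this set, make \'etale base changes and pass to a subsequence. We may then assume that the complements belong to a family $(\Gamma_b)$ over a smooth irreducible base, with a fibrewise log resolution whose strata have irreducible fibres. We may also assume that $v_j=v_{b_j,\alpha_j}$, where the $\alpha_j$ lie in the cone of a fixed stratum of lc places.

By \eqref{eq:PL} and Noetherian induction, we can refine the stratification so that $A(v_{b,\alpha})$ is independent of $b$. The function $S(v_{b,\alpha})$ is continuous in $\alpha$ \cite[Proposition 2.4]{BLX22}. We claim that it is also independent of $b$; the argument is that of \cite[Proposition 4.1]{BLX22}.

For rational $\alpha$, a toroidal blow-up of the family makes $v_{b,\alpha}$ a multiple of $\ord_E$, where $E$ has coefficient one in the crepant boundary $\Gamma^+-\Gamma^-$. Here $\Gamma^-$ is exceptional and does not contain $E$. Let $x>0$ be rational, let $\delta>0$ be small and rational, and let $D$ be the pullback of a general $\Q$-member of $L$. On each fibre $Y_b$,
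\[
\vol\bigl(K_{Y_b}+\Gamma^+_b-\delta xE_b+\delta D\bigr)=\delta^n\vol(L;\ord_{E_b}\ge x).
\]
The left-hand side is constant in log smooth families of lc pairs \cite[Theorem 1.8]{HMX13}. This proves the claim.

Since $A(v_j)$ is bounded, we may assume that $\alpha_j\to\alpha$. Then $\beta(v_{b,\alpha})=0$ for every $b$. By Proposition \ref{prop:rational}, there is a rational $\alpha'$ close to $\alpha$ with $\beta(v_{b,\alpha'})=0$. By Lemma \ref{lem:ss}, $v'=v_{b_j,\alpha'}$ is a product valuation. Choose a rational $\alpha''$ close to $\alpha$ which dominates, in each coordinate, $\alpha'$ and all $\alpha_j$ with $j\gg0$. Then $v''=v_{b_j,\alpha''}$ has the required properties.
\end{proof}

\section{Coercivity}\label{sec:coercive}

\begin{proposition}\label{prop:ray}
Let $(u_s)_{s>0}$ be a psh path in $\cE$, with $u_s\le\phi_\fs+Cs$ and $u_s\to\phi_\fs$ in $L^1$ as $s\to0$. Put
\[
e=\lim_{s\to\infty}\bE(u_s)/s,\qquad \ell=\liminf_{s\to\infty}\bL(u_s)/s .
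\]
If $(X,\F,t)$ is $t$-K-semistable, then $e\le\ell$. If it is $t$-K-polystable and $e=\ell$, then $d_G(u_s)=o(s)$.
\end{proposition}

\begin{proof}
The Legendre transform $\hat u_\lambda=\inf_{s>0}(u_s-\lambda s)\le\phi_\fs$ is concave and decreasing in $\lambda$. It is psh for $\lambda$ less than some number $\lambda^+$, and identically $-\infty$ for $\lambda>\lambda^+$. We have $u_s=\sup_\lambda(\hat u_\lambda+\lambda s)\le\phi_\fs+\lambda^+s$. So $e\le\lambda^+$, and if $e=\lambda^+$ then $d_1(u_s,\phi_\fs+\lambda^+s)=o(s)$. We may therefore assume that $\ell<\lambda^+$.

Put $g_\lambda=e^{\phi_\fs-\hat u_\lambda}$. Since $\bL(u_s)\ge\bL(\hat u_\lambda)+\lambda s$, we have $\|g_\lambda\|=\infty$ for all $\lambda>\ell$. On the other hand, $\hat u_\lambda\to\phi_\fs$ as $\lambda\to-\infty$. By semicontinuity of singularity exponents \cite{DK01}, $g_\lambda$ lies in any prescribed $L^q(Y)$ for $\lambda\ll0$. By \eqref{eq:holder} and Lemma \ref{lem:tor}, we can fix $\lambda_0<\ell$ such that
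\begin{equation}\label{eq:lambda0}
\|g_{\lambda_0}^2\|<\infty,\qquad v(\hat u_{\lambda_0})\le A(v)/2\quad\text{for all divisorial }v .
\end{equation}

\emph{Step 1. For each $\lambda\in(\ell,\lambda^+)$ there is an lc place $E$ of an $N_0$-complement with $\ord_E(\hat u_\lambda)\ge A(E)$.}

Choose $\theta\in(0,1)$ with $\lambda'=(1-\theta)\lambda+\theta\lambda_0>\ell$. By concavity, $g_{\lambda'}\le g_\lambda^{1-\theta}g_{\lambda_0}^\theta$. So \eqref{eq:holder} and \eqref{eq:lambda0} give $\|g_\lambda^{c_0}\|=\infty$, where $c_0=(1-\theta)/(1-\theta/2)<1$.

Fix a rational $c_1\in(c_0,1)$. Apply (P3) to $m\hat u_\lambda$, with $m$ large and divisible. We obtain sections $\sigma_i$ of $(m+k)L$ with base ideal $\J(m\hat u_\lambda)\cdot\mathcal O_Y(-H)$. Put $\gamma=(\sum|\sigma_i|^2_{\phi_\fs})^{1/m}$, so that $g_\lambda\gamma\in L^m(Y)$. Write $g_\lambda^{c_0}=\gamma^{-c_0}(g_\lambda\gamma)^{c_0}$. For $m\gg0$, \eqref{eq:holder} then forces $\|\gamma^{-c_1}\|=\infty$.

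For $m\gg0$ we also have $c_1(1+k/m)<1$, so $\phi_\fs+c_1\log\gamma$ is an algebraic metric. It is not klt, by Lemma \ref{lem:est}. Corollary \ref{cor:place} gives $E$ with
\[
A(E)\le c_1\Bigl(\ord_E(\hat u_\lambda)+\frac1m\ord_E(H)\Bigr)\le c_1\ord_E(\hat u_\lambda)+\frac CmA(E).
\]
The constant $C$ does not depend on $m$ or $E$, so the claim holds for $m\gg0$.

\emph{Step 2.} The function $\lambda'\mapsto\ord_E(\hat u_{\lambda'})$ is convex. By \eqref{eq:lambda0}, it has a supporting line of positive slope at $\lambda$. So a positive multiple $v$ of $\ord_E$ satisfies
\[
v(\hat u_{\lambda'})\ge A(v)+\lambda'-\lambda\qquad\text{for all }\lambda'<\lambda^+ .
\]
Taking $\lambda'=\lambda_0$ gives $A(v)\le2(\lambda-\lambda_0)$. By the definition of $\psi^v$, we also get
\begin{equation}\label{eq:dominate}
u_s\le\psi^v_s+(\lambda-A(v))s .
\end{equation}
By (P4) and Lemma \ref{lem:ss}, it follows that $0\le\beta(v)\le\lambda-e$. Letting $\lambda$ decrease to $\ell$, we obtain $e\le\ell$.

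\emph{Step 3.} Suppose that the structure is $t$-K-polystable and that $e=\ell$. Let $\lambda_j$ decrease to $e$. Step 2 gives valuations $v_j$ to which Proposition \ref{prop:compact} applies. Let $\epsilon$, $j$, $v'$ and $v''$ be as in that proposition, and put $\kappa_j=\lambda_j-A(v_j)$. By \eqref{eq:dominate}, $u_s\le\psi^{v''}_s+\kappa_js$. Hence, by (P1) and (P4),
\[
\lim_{s\to\infty}s^{-1}d_1(u_s,\psi^{v''}_s+\kappa_js)=S(v'')+\kappa_j-e\le\epsilon+\lambda_j-e .
\]

Fix a large divisible $m$. Let $(\sigma_i)$ be an eigenbasis of $H^0(X,mL)$ for the one-parameter subgroup of $G$ defined by $v'$, and put
\[
\vartheta_s=\frac1m\log\sum_i|\sigma_i|^2e^{v'(\sigma_i)s}.
\]
This ray lies in one orbit of $G\times\R$, and $\bE(\vartheta_s)=sS(v')+O(1)$. Since $v'\le v''$, we have $\vartheta_s\le\psi_s^{v''}+O(1)$. So $d_1(\vartheta_s,\psi^{v''}_s)\le\epsilon s+O(1)$. Altogether,
\[
\limsup_{s\to\infty}d_G(u_s)/s\le2\epsilon+\lambda_j-e .
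\]
Let $j\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{theorem}\label{thm:coercive}
If $(X,\F,t)$ is $t$-K-polystable, then $\bD$ and $\bD_B$ are $G$-invariant and bounded below by $\epsilon\,d_G-C$ on $\cE$.
\end{theorem}

\begin{proof}
The linear algebraic group $G$ acts naturally on $L$, and it preserves $\bL$ and $\bL_B$. The difference $\bE(g^*\phi)-\bE(\phi)$ is independent of $\phi$ and defines a continuous homomorphism $G\to\R$. It has at most logarithmic growth in $g$, so it vanishes on unipotent elements. On a one-parameter subgroup $\mathbb G_m\to G$ it is determined by $\bE\NA$ of the associated product configuration, with its natural linearisation. For this configuration $(1-t)K_{\bar\X/\PP^1}+tK_{\F_{\bar\X}}=-\bar\cL$, so $\DF=-\bE\NA$. Semistability, applied to the subgroup and its inverse, gives $\bE\NA=0$. This proves invariance.

By Lemma \ref{lem:compare} and approximation, it suffices to bound $\bD_B$ from below on bounded metrics. Suppose that there are bounded metrics $\phi^j$ with $\bD_B(\phi^j)\le d_G(\phi^j)/j-j$. Since $\bD_B$ is bounded below on $d_1$-balls, $d_G(\phi^j)\to\infty$. Acting by $G\times\R$, we may assume that $d_1(\phi_\fs,\phi^j)\le d_G(\phi^j)+1$.

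Let $(\phi^j_s)$ be the unit speed geodesic from $\phi_\fs$ to $\phi^j$. The triangle inequality, Proposition \ref{prop:convex} and (P1) give
\[
d_G(\phi^j_s)\ge s-1,\qquad
\bD_B(\phi^j_s)\le C+s/j,\qquad
\phi^j_s\le\phi_\fs+Cs,\qquad
\bE(\phi^j_s)=e_js,
\]
with $|e_j|\le1$. Pass to a subsequence such that $e_j\to e_\infty$ and the geodesics converge in $L^1_{\mathrm{loc}}$ to a psh path $(u_s)$, with $\phi^j_s\to u_s$ for almost every $s$. For such $s$, (P2) and Lemma \ref{lem:compare} give
\[
\bE(u_s)\ge e_\infty s,\qquad \bL(u_s)\le e_\infty s+C .
\]
In particular $u_s\to\phi_\fs$ as $s\to0$.

Proposition \ref{prop:ray} now shows that $e=\ell=e_\infty$, and hence that $d_G(u_s)=o(s)$. The function $\bE(u_s)$ is convex, tends to $0$ as $s\to0$, and has slope $e_\infty$ at infinity. So $\bE(u_s)=e_\infty s$. By (P2), $d_1(\phi^j_s,u_s)\to0$ for almost every $s$. Therefore $d_G(u_s)\ge s-1$, a contradiction.
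\end{proof}

\section{Proofs of the main theorems and applications}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:coercive} shows that (1) implies (3). Theorem \ref{thm:converse} shows that (2) implies (1), and gives uniqueness.

Assume (3). Then $\bD_B$ is also $G$-invariant and satisfies the same bound, by Lemma \ref{lem:compare}. After acting by $G\times\R$, a minimising sequence for $\bD_B$ is $d_1$-bounded. By (P2) and Lemma \ref{lem:compare}, an $L^1$-limit of it is a minimiser. Proposition \ref{prop:EL} then gives (2). Every solution is a minimiser by Corollary \ref{cor:min}, so it is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The same argument produces a minimiser of $\bD$, which solves \eqref{eq:KE} by Proposition \ref{prop:EL}. If $h=1$, the two equations coincide and Theorem \ref{thm:main} applies.

Let $X$ be smooth and let $f:X\to Z$ be a contraction inducing $\F$. Square-integrable holomorphic functions on $U_z$ extend to the smooth projective fibre, so $h=1$. The equation reads $\MA(\phi)=c\,e^{-\Psi_\phi}$. The metric $\Psi_\phi$ is psh, and it is locally bounded over the set $Z^\circ$ of regular values. By the openness theorem, $e^{-\Psi_\phi}\in L^{1+\epsilon}(X)$. By \cite[Theorem 10.1]{BBEGZ19}, the Laplacian of $\phi$ is then locally bounded over $Z^\circ$.

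The fibres are compact, so $\rho_\phi$ has the same H\"older regularity over $Z^\circ$ as $\phi$. In particular, the right-hand side of the equation is positive and H\"older continuous there. Hence $\phi$ is $C^{2,\alpha}$ by \cite{Wan12}, and smooth by Schauder estimates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $\omega$ be an adjoint K\"ahler--Einstein metric. Its stabiliser $\mathbb K\subset G$ is compact. For $g\in G$, the metric $g^*\omega$ is another solution. By Theorem \ref{thm:unique}, $g^*\omega=(e^\xi)^*\omega$ for some $\xi\in i\operatorname{Lie}\mathbb K$. So $G=\mathbb K\exp(i\operatorname{Lie}\mathbb K)=\mathbb K^\C$.

If the structure is $t$-K-stable, then $G$ is reductive and contains no $\mathbb G_m$, so it is trivial. Theorem \ref{thm:coercive} and (P1) give
\[
\bD(\phi)\ge\epsilon\bigl(\sup(\phi-\phi_\fs)-\bE(\phi)\bigr)-C .
\]
Along the rays in (P5), Lemma \ref{lem:slope} then yields $\DF\ge\epsilon J\NA$. The converse holds because $J\NA>0$ for non-trivial normal test configurations \cite{BHJ17}.
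\end{proof}

\begin{example}
Let $\F$ be a general pencil of curves of degree $d\ge2$ on $\PP^2$, and let $0<t<3/(2d)$. Then $L=\mathcal O(3-2dt)$ is ample. The singularities of $\F$ are of the form $x\partial_x\pm y\partial_y$, so $\F$ is log canonical. Since $\PP^2$ is K-semistable,
\[
A\ge(1-t)A_{\PP^2}\ge\frac{3(1-t)}{3-2dt}\,S ,
\]
and the last factor is greater than $1$. Every test configuration satisfies $\bE\NA\le S(v_E)+\varphi(v_E)$. So \eqref{eq:DF} shows that $(\PP^2,\F,t)$ is $t$-K-stable. Hence it has a unique adjoint K\"ahler--Einstein metric, and \eqref{eq:KE} is solvable.

The exceptional curve over a base point has $A=2(1-t)$. Thus $h=1$ for a pencil of conics with $1/2\le t<3/4$, and there the two equations agree. For $t<1/2$ we have $h=\binom{d+2}2-1$, so the case $h>1$ already occurs on $\PP^2$.
\end{example}

\end{document}
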